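\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\acl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}

\title{Cycles of derived embeddings and $K$-inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed chain of smooth complex projective varieties, in which every step is either
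a $K$-inequality or a fully faithful functor of derived categories, consists of $K$-equivalences and equivalences.
In particular, a derived embedding never goes against a strict $K$-inequality, and a fully faithful functor between
the derived categories of $K$-equivalent varieties is an equivalence. We deduce that descending chains
of derived categories of varieties of general type stabilize.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

There are two natural ways to say that a smooth projective variety $X$ is smaller than another one $Y$.
One can ask for a fully faithful functor $\bD(X)\to\bD(Y)$ between the bounded derived categories of coherent sheaves,
or one can compare the canonical classes. Throughout the paper we work over $\C$, and functors are exact and $\C$-linear.

\begin{defi}[\cite{Ka17}]\label{defk}
A birational map $X\dashrightarrow Y$ is a {\sf $K$-inequality}, written $X\le_K Y$, if on a common resolution
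$X\xleftarrow{\ \mu\ }\Gamma\xrightarrow{\ \nu\ }Y$ the class $\nu^*K_Y-\mu^*K_X$ is effective.
It is a {\sf $K$-equivalence} if this class is zero, and is {\sf strict} otherwise.
\end{defi}

The DK hypothesis \cite{Ka02,Ka17} predicts that a $K$-equivalence gives an equivalence of derived categories and
that a $K$-inequality gives an embedding. The second prediction has recently been disproved \cite{ZZ}, so the two
orders are different. One would still like to know that they never contradict each other. Can $\bD(Y)$ embed
into $\bD(X)$ when $X\le_KY$ is strict? Can an embedding between $K$-equivalent varieties have a nonzero orthogonal complement?
The second question is nontrivial even for $X=Y$, where the negative answer was conjectured by Canonaco and Stellari \cite[\S6]{CS}.
Additive invariants do not decide it, because the complement could be a phantom category.

Our main result answers both questions.

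\begin{theo}\label{main}
Let $X_0,X_1,\dots,X_m=X_0$ be smooth projective varieties. Assume that for each $0\le i<m$ we are given either
a $K$-inequality $X_i\le_KX_{i+1}$ or a fully faithful functor $\bD(X_i)\to\bD(X_{i+1})$.
Then all these $K$-inequalities are $K$-equivalences and all these functors are equivalences.
\end{theo}

No positivity of the canonical classes is assumed, and the functors need not be related to the birational maps in any way.
Cycles of length one and two give the following. In part (3) we also use that a nonzero full functor is faithful \cite{COS}.

\begin{cor}\label{maincor}
Let $X$ and $Y$ be smooth projective varieties.
\begin{enumerate}
\item If $X\le_KY$ is a strict $K$-inequality, then $\bD(Y)$ does not embed into $\bD(X)$.
\item If $X$ and $Y$ are $K$-equivalent, then every fully faithful functor $\bD(X)\to\bD(Y)$ is an equivalence.
\item Every nonzero full endofunctor of $\bD(X)$ is an equivalence.
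\end{enumerate}
\end{cor}

Thus the equality part of the DK hypothesis reduces to the construction of an embedding.
We also obtain a finiteness statement for chains which do not close up.

\begin{theo}\label{dcc}
Let $\dots\to\bD(X_2)\to\bD(X_1)\to\bD(X_0)$ be fully faithful functors, with all $X_i$ smooth and projective. Assume either that all $X_i$
are of general type, or that $-K_{X_0}$ is big and all $X_i$ have the same dimension. Then all but finitely many
of the functors are equivalences.
\end{theo}

Let us describe the proof of Theorem~\ref{main}. The kernel $\cE$ of a fully faithful functor between varieties of equal dimension
carries a canonical Higgs field $\cE\to\cE\otimes(\omega_X^{-1}\boxtimes\omega_Y)$. Its spectral variety $\Sigma$ is a projective
family of triples $(x,y,\ell)$, where $\ell$ is a linear map from the canonical line at $x$ to the canonical line at $y$.
A $K$-inequality gives a family of the same kind. In section~\ref{s-spec} we show that the fibers of $\Sigma$ over $X$ are connected and
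that $\ell\ne0$ on some component which dominates both $X$ and $Y$.

The first main step is a criterion: if $\ell$ vanishes nowhere on one such component, then the functor is an equivalence (section~\ref{s-crit}).
To pass from this component to all the others we use a rigidity property of line bundles, proved in section~\ref{s-prel}.

The second step is to find such a component when the varieties form a cycle. Iterating the correspondences, we construct
almost holomorphic fibrations $X_i\dashrightarrow B_i$ whose general fibers have torsion canonical class.
The cycle induces a birational automorphism of $B_0$ (section~\ref{s-fib}). We show that this automorphism does not increase the log discrepancies of a
certain pair. It then preserves them for reasons of volume, and this excludes zeros of $\ell$ (section~\ref{s-vol}).

Characteristic zero is used in an essential way, and we make no claim about other fields.
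We also do not know whether the bigness assumptions in Theorem~\ref{dcc} can be removed.

\bigskip

We finish with the relation to earlier work. For an equivalence the Higgs field is an isomorphism. This is the basis
of the reconstruction theorem of Bondal and Orlov \cite{BO} and of Kawamata's theorem \cite{Ka02} that derived equivalent varieties with
$K$ or $-K$ big are $K$-equivalent. We follow Kawamata in studying components of the support of the kernel. He asked in
\cite[\S2]{Ka17} what remains true for embeddings; Proposition~\ref{big} answers this for varieties of general type.
Bridgeland \cite{Br} proved that an embedding compatible with the Serre functors is an equivalence, which gives
Corollary~\ref{maincor}(2),(3) when the canonical class is trivial. These statements also hold when $\bD(Y)$ is indecomposable, see \cite{KO}.
Olander \cite{Ol} proved that an embedding $\bD(X)\to\bD(Y)$ forces $\dim X\le\dim Y$. Li, Lin and Zhao \cite{LLZ} proved that $X$ and $Y$
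are birational if some skyscraper sheaf is sent to a shifted skyscraper sheaf.

Corollary~\ref{maincor}(2),(3) and Theorem~\ref{dcc} would follow from the nonvanishing conjecture of Kuznetsov \cite{Ku},
but that conjecture is false \cite{GO,Kr}. Theorem~\ref{dcc} is a case of his Noetherianity conjecture, see \cite[\S6]{CS}.

Several of our tools are adapted from elsewhere. The spectral construction is that of \cite{BNR}. Traces of Atiyah classes are used
as in \cite{BF,KM}, and their use at a generic point goes back to Mumford's argument on zero-cycles \cite{Mu}.
The fibrations of section~\ref{s-fib} are a variant of the quotients of Campana and Koll\'ar \cite[IV.4]{Ko}.
The comparison of $K$-unequal models by volume is due to Batyrev, Kontsevich and Wang, see \cite{Ba,Wa}.

\section{Preliminaries on generic points and line bundles}\label{s-prel}

\subsection{Generic points}

Fix a countable algebraically closed subfield $k\subset\C$ over which the varieties, maps and kernels under consideration are defined.
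Unless stated otherwise, varieties and line bundles are defined over $k$, and a {\sf point} is a $\C$-point.
For a finite tuple $a$ of points, $\acl a$ is the algebraic closure of $k(a)$ in $\C$, and $\td(b/a)$ is the transcendence degree of $k(a,b)$ over $k(a)$.

The {\sf locus} of a point over a subfield $K\subset\C$ is its closure in the $K$-Zariski topology; by default $K=k$. The points of the locus of $b$ are
the {\sf specializations} of $b$, and $b$ is {\sf generic} if its locus is the whole variety.
Every irreducible closed subset defined over $\acl a$ is the locus of a point over $\acl a$.
Two points with the same locus over a countable field $K$ are conjugate under $\operatorname{Aut}(\C/K)$.
In particular, given $a,b,c$, we can replace $c$ by a conjugate over $\acl b$ which is {\sf independent} of $a$ over $b$, that is, satisfies $\td(c/a,b)=\td(c/b)$.

\subsection{Comparison of line bundles}

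We write $M_b$ for a triple consisting of a projective variety, a line bundle $M$ on it, and a point $b$ of it.

\begin{defi}
We write $M_b\le M'_{b'}$ if a positive power of $M^{-1}\boxtimes M'$ has a nonzero section on the normalization of the locus of $(b,b')$.
We write $M_b\sim M'_{b'}$ if the opposite inequality holds as well, that is, if $M^{-1}\boxtimes M'$ is torsion on this normalization. Put
\begin{equation*}
\delta(M_b)=\min\{\td(k(b')/k)\mid M'_{b'}\sim M_b\}.
\end{equation*}
\end{defi}

The Iitaka dimension does not change under pullback along a surjective morphism of normal projective varieties \cite[Thm.~5.13]{Ue}.
So the inequality can be checked on any normal projective variety which surjects onto the locus of $(b,b')$.
Passing to the locus of a triple, we see that $\le$ is transitive.
Both relations are invariant under $\operatorname{Aut}(\C/k)$. The relation $\sim$ is also preserved by specialization of the pair $(b,b')$.

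\begin{lemma}\label{refl}
Let $M$ be a line bundle on a projective variety $B$. If $M_b\le M_{b'}$ and the locus of $(b,b')$ contains the diagonal of $B\times B$, then $M_b\sim M_{b'}$.
\end{lemma}
\begin{proof}
Among the irreducible closed subsets of $B\times B$ which contain the given locus and whose generic points satisfy the inequality,
choose a maximal one $S$. It suffices to prove the claim for a generic point $(a,b)$ of $S$.
Both $a$ and $b$ are generic in $B$. The irreducible components of the fiber $S_b=\{c\mid(b,c)\in S\}$ are conjugate over $k(b)$.
So each of them contains $b$ and has dimension $\dim S-\dim B$. The same holds for $S_a$.

Choose $c$ such that $(b,c)$ is generic in $S$ and $c$ is independent of $a$ over $b$. The locus $C$ of $c$ over $\acl{a,b}$ is a component of $S_b$.
It contains $b$, hence $(a,c)$ specializes to $(a,b)$. Since $M_a\le M_c$, maximality shows that $(a,c)$ is generic in $S$.
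Therefore $C\subset S_a$, and by dimension $C$ is a component of $S_a$. So $a\in C\subset S_b$, that is, $(b,a)\in S$.
This point has transcendence degree $\dim S$, so it is generic in $S$ and $M_b\le M_a$.
\end{proof}

\begin{prop}\label{rigid}
Assume that $N_a\le M_b$ and that $(a,b)$ specializes to a pair $(a,b_0)$ with $N_a\sim M_{b_0}$.
If $\delta(M_b)\le\delta(N_a)$, then $N_a\sim M_b$.
\end{prop}
\begin{proof}
Choose $M'_c\sim M_b$ with $c$ generic in a variety $B'$ of dimension $\delta(M_b)$. As $B'$ is projective,
$(a,b,c)$ specializes to $(a,b_0,c_0)$ for some $c_0$. Then $M'_{c_0}\sim M_{b_0}\sim N_a$, so
\begin{equation*}
\td(k(c_0)/k)\ge\delta(N_a)\ge\dim B'.
\end{equation*}
Thus $c_0$ is generic in $B'$. We have to prove that $N_a\sim M'_c$, and for this we may replace $c$ by a conjugate over $k(a)$.
The point $c_0$ lies in the locus of $c$ over $k(a)$, so we may assume that it lies in the locus of $c$ over $\acl{a,c_0}$.
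Then $(c_0,c)$ specializes to $(c_0,c_0)$, so its locus contains the diagonal of $B'\times B'$.
Since $M'_{c_0}\sim N_a\le M'_c$, Lemma~\ref{refl} applies.
\end{proof}

Passing to inverse line bundles, we get the same statement with the assumption $M_b\le N_a$ in place of $N_a\le M_b$.

\section{The spectral correspondence}\label{s-spec}

\subsection{Higgs fields}

Let $L$ be a line bundle on a smooth projective variety $W$ over a field. Let $\pi:\Tot(L)\to W$ be its total space and $\tau$ the tautological
section of $\pi^*L$. A {\sf Higgs field} on $E\in\bD(W)$ is a morphism $u:E\to E\otimes L$. Its {\sf spectral variety} is the support of
\begin{equation*}
\tilde E=\Cone\big(\pi^*E\xrightarrow{\ u-\tau\ }\pi^*(E\otimes L)\big).
\end{equation*}
It may be reducible. Its formation commutes with derived restriction to smooth subvarieties of $W$. The map $u-\tau$ is injective on cohomology sheaves.
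So $\cH^i(\tilde E)$ is the sheaf $\cH^i(E)\otimes L$ on which $\tau$ acts by $u$, and $\pi_*\tilde E\cong E\otimes L$.
It follows that the spectral variety is finite over $W$, and that its decomposition into connected components gives a direct sum decomposition of $E$.

\subsection{The trace form}

Let $Y$ be a smooth projective variety of dimension $n$. Let $R$ be a field containing $k$ or the coordinate ring of a smooth affine variety.
A $k$-derivation $\partial$ of $R$ gives a flat homomorphism $R\to R[\epsilon]/\epsilon^2$, $r\mapsto r+\epsilon\partial r$.
Extending scalars along it and restricting them along the standard inclusion, we get an exact functor $J_\partial$ on coherent sheaves on $Y_R$
and an exact sequence of functors
\begin{equation}\label{jets}
0\to\operatorname{id}\to J_\partial\to\operatorname{id}\to0.
\end{equation}
Let $\kappa_\partial:E\to E[1]$ be the connecting morphism, the Atiyah class of $E\in\bD(Y_R)$ in the direction $\partial$.
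For derivations $\partial_1,\dots,\partial_n$ and a Higgs field $u:E\to E\otimes\omega_Y$ put
\begin{equation*}
\Psi(E,u)=\tr(u\circ\kappa_{\partial_1}\circ\dots\circ\kappa_{\partial_n})\in H^n(Y_R,\omega_Y)=R.
\end{equation*}
This commutes with passing from $R$ to its fraction field.

\begin{lemma}\label{trace}
Let $R$ be a field.
\begin{enumerate}
\item $\Psi$ is additive in short exact sequences of sheaves with Higgs fields, and $\Psi(E,u)=\sum(-1)^i\Psi(\cH^i(E),\cH^i(u))$.
\item $\Psi(E,u)$ is a sum of terms $\pm\Psi(\pi_*G,\tau)$, where each $G$ is a coherent sheaf on an integral closed subscheme of the spectral variety.
\item If $E$ is supported on $W_R$ for a closed subset $W\subsetneq Y$ defined over $k$, then $\Psi(E,u)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Filter $E$ by a $u$-invariant subsheaf in the first case and by the canonical truncations in the second.
Then $u$ lifts to the filtered derived category. So does $\kappa_\partial$, because the functors in \eqref{jets} are exact, and it
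induces $\kappa_\partial$ on the graded pieces. The trace of a morphism in the filtered derived category
is the sum of its traces on the graded pieces \cite[V.3.7]{Il}.

(2) Apply (1) and d\'evissage to the coherent sheaves on $\Tot(\omega_Y)_R$ which correspond to $(\cH^i(E),\cH^i(u))$.

(3) We use Noetherian induction on $W$. The filtrations by products of the ideals of the components of $W$ are $u$-invariant. So by (1) we may assume that $W$ is
integral and $E$ is a sheaf of $\cO_{W_R}$-modules. Let $\sigma:W'\to W$ be a resolution over $k$.
The sheaf $\sigma^*E$ has the Higgs field $\sigma^*u$, and $\Ext^n(\sigma^*E,\sigma^*E)=0$ since $\dim W'<n$.
The classes $\kappa_\partial$ commute with $R\sigma_*$ by flat base change, so $\Psi$ vanishes on $R\sigma_*\sigma^*E$.
The sheaves $R^i\sigma_*\sigma^*E$ for $i>0$, and the kernel and cokernel of $E\to\sigma_*\sigma^*E$, are supported on a smaller closed subset defined over $k$.
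We conclude by (1) and induction.
\end{proof}

\subsection{The correspondence of a functor}

Let $F:\bD(X)\to\bD(Y)$ be fully faithful, with $\dim X=\dim Y=n$. By \cite{Or,BV} it is the Fourier--Mukai functor of a kernel $\cE\in\bD(X\times Y)$.
Its left and right adjoints $F^L$, $F^R$ have kernels $\cE^\vee\otimes\omega_Y[n]$ and $\cE^\vee\otimes\omega_X[n]$, and the units and counits are induced
by morphisms of kernels \cite{CW}. Full faithfulness means that the counit $F^LF\to\operatorname{id}$ is an isomorphism of kernels, so it holds over
every field containing $k$. Put
\begin{equation*}
L=\omega_X^{-1}\boxtimes\omega_Y,\qquad E_x=F(\cO_x).
\end{equation*}

Let $x$ be a point of $X$ with values in a field $R$. A derivation $\partial$ of $R$ gives a tangent vector $\partial x\in T_xX=\Ext^1(\cO_x,\cO_x)$, and by construction
the class $\kappa_\partial$ of $E_x$ is $F(\partial x)$.
Consider the pushforward $\cH$ of $R\mathcal{H}om(\cE,\cE)$ to $X$. Its derived fibers have cohomology $\Ext^\bullet(E_x,E_x)\cong\Lambda^\bullet T_xX$, of constant dimension.
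So its cohomology sheaves are locally free, and the Atiyah classes identify them with $\Lambda^iT_X$.
By relative Serre duality the pushforward of $R\mathcal{H}om(\cE,\cE\otimes\omega_Y)$ is $\cH^\vee[-n]$. Its lowest cohomology sheaf is $\omega_X$, in degree~$0$.
Therefore $\Hom(\cE,\cE\otimes L)$ is one-dimensional. It has a generator $s$ whose restrictions $s_x:\omega_{X,x}\to\Hom(E_x,E_x\otimes\omega_Y)$ satisfy
\begin{equation}\label{norm}
\Psi(E_x,s_x(\alpha))=\alpha(\partial_1x\wedge\dots\wedge\partial_nx)\qquad\text{for all }\alpha\in\omega_{X,x}.
\end{equation}
Here $\omega_{X,x}$ is the fiber of $\omega_X$ at $x$.

\begin{defi}
The {\sf spectral correspondence} of $F$ is the spectral variety $\Sigma\subset\Tot(L)$ of $(\cE,s)$.
\end{defi}

Thus $\Sigma$ is projective, and its points are triples $(x,y,\ell)$ with $\ell:\omega_{X,x}\to\omega_{Y,y}$ a linear map.
We call such a point an {\sf arrow} from $x$ to $y$ if $\ell\ne0$. An arrow is {\sf generic} if both $x\in X$ and $y\in Y$ are generic.
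The fibers of $\Sigma$ over $x$ and over $y$ are denoted by $\Sigma_x$ and $\Sigma^y$.

\begin{prop}\label{spec}
The spectral correspondence has the following properties.
\begin{enumerate}
\item It contains a generic arrow.
\item Every fiber $\Sigma_x$ is connected.
\item If a connected component of $\Sigma^y$ consists of arrows, then $\Sigma^y$ is connected.
\end{enumerate}
Moreover, in the situation of $(3)$ the sheaf $\cO_y$ is in the image of $F$.
\end{prop}
\begin{proof}
(1) Let $x$ be generic and $\alpha\ne0$. Choose $k$-derivations of $\C$ such that the vectors $\partial_ix$ form a basis of $T_xX$.
Then $\Psi(E_x,s_x(\alpha))\ne0$ by \eqref{norm}, and the spectral variety of $(E_x,s_x(\alpha))$ is identified with $\Sigma_x$.
By Lemma~\ref{trace}(2) there is a sheaf $G$ on an integral subscheme $C\subset\Sigma_x$ with $\Psi(\pi_*G,\tau)\ne0$.
Clearly $C$ is not contained in the zero section. By Lemma~\ref{trace}(3) its image in $Y$ lies in no proper closed subset defined over $k$.
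So a very general point of $C$ is a generic arrow.

(2) The object $E_x$ is indecomposable.

(3) Consider the morphism $c:F^R\cong F^LFF^R\to F^L$. The morphism $F(c)$ is the composition $FF^R\to\operatorname{id}\to FF^L$ of the counit and the unit.
In particular $c\ne0$. Since $c$ is induced by a morphism of kernels, it is a nonzero multiple of the transpose of $s$.
The given component of $\Sigma^y$ determines a nonzero direct summand $P$ of $\cE|_{X\times\{y\}}$ such that the corresponding entry $P\to P\otimes L$ of $s$ is an isomorphism.
Dualizing, we get a summand $Q\ne0$ of $F^R(\cO_y)$ and a summand $Q'$ of $F^L(\cO_y)$ such that the composition $F(Q)\to\cO_y\to F(Q')$ is an isomorphism.
Hence $\cO_y\cong F(Q)$. So $F^R(\cO_y)\cong Q$ is indecomposable. The same then holds for $\cE|_{X\times\{y\}}$, and $\Sigma^y$ is connected.
\end{proof}

\subsection{The correspondence of a $K$-inequality}

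In the notation of Definition~\ref{defk}, let $D$ be an effective divisor in the class $\nu^*K_Y-\mu^*K_X$. Then $D+K_{\Gamma/Y}$ is linearly equivalent to the effective
exceptional divisor $K_{\Gamma/X}$, hence is equal to it. So the identification of rational forms gives a morphism $\iota:\mu^*\omega_X\to\nu^*\omega_Y$ with zero divisor $D$.
We define the {\sf spectral correspondence} $\Sigma$ of the $K$-inequality as the image of $(\mu,\nu,\iota):\Gamma\to\Tot(L)$.
Properties (1)--(3) of Proposition~\ref{spec} hold for it, because $\mu$ and $\nu$ are birational and have connected fibers.

\section{A criterion for an equivalence}\label{s-crit}

Let $\Sigma$ be a spectral correspondence of either kind. In the relations of section~\ref{s-prel} we abbreviate $(\omega_X)_x$ and $(\omega_Y)_y$ to $\omega_x$ and $\omega_y$.
If $(x,y,\ell)$ is an arrow, then the tautological section is nonzero on its locus, which is projective. Hence $\omega_x\le\omega_y$.

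\begin{defi}
A point $(x,y,\ell)\in\Sigma$ is {\sf neutral} if $\ell\ne0$ and $\omega_x\sim\omega_y$.
\end{defi}

A nonzero section of a torsion line bundle on a projective variety has no zeros. So every specialization of a neutral point is neutral.

\begin{theo}\label{crit}
Assume that $\Sigma$ contains a neutral generic arrow. If $\Sigma$ comes from a $K$-inequality, then this is a $K$-equivalence.
If $\Sigma$ comes from a functor, then this functor is an equivalence.
\end{theo}
\begin{proof}
In the first case $\Sigma$ is the locus of the given arrow, so $\iota$ has no zeros.

Consider the second case. The locus of the given arrow surjects onto $X$ and onto $Y$, so every fiber $\Sigma_x$ and every fiber $\Sigma^y$ contains a neutral point.
We claim that all points of $\Sigma$ are neutral. If not, let $d$ be the largest of the numbers $\delta(\omega_x)$, $\delta(\omega_y)$, where $(x,y,\ell)$ runs over
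the points of $\Sigma$ which are not neutral.

Suppose first that $d=\delta(\omega_x)$ for some $x$ such that $\Sigma_x$ contains a point which is not neutral.
Let $C$ be an irreducible component of $\Sigma_x$ which contains a neutral point $(x,y_0,\ell_0)$. Let $(x,y,\ell)$ be a point with locus $C$ over $\acl x$.
It specializes to $(x,y_0,\ell_0)$, so $\ell\ne0$ and $\omega_x\le\omega_y$. If it were not neutral, we would have $\delta(\omega_y)\le d=\delta(\omega_x)$, and
Proposition~\ref{rigid} would give $\omega_x\sim\omega_y$, which is absurd. So it is neutral, and hence so are all points of $C$.
As $\Sigma_x$ is connected, all its points are neutral, a contradiction.

Suppose now that $d=\delta(\omega_y)$ for some $y$ such that $\Sigma^y$ contains a point which is not neutral. The same argument, with the remark after Proposition~\ref{rigid},
shows that a connected component of $\Sigma^y$ consists of neutral points. By Proposition~\ref{spec}(3) this component is the whole fiber, and again we have a contradiction.

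Thus every $\Sigma^y$ is nonempty and consists of arrows. By Proposition~\ref{spec} the image of the functor contains all sheaves $\cO_y$.
The image is admissible and has zero orthogonal, so it is equal to $\bD(Y)$.
\end{proof}

\section{The fibrations associated with a cycle}\label{s-fib}

In this section and in the first three parts of the next one we fix a cycle as in Theorem~\ref{main} and extend it periodically to all integers $i$.
By \cite{Ol} all $X_i$ have the same dimension $n$. Let $\Sigma_i$ be the spectral correspondence of the step from $X_i$ to $X_{i+1}$.

\subsection{Arrows}

From now on the arrows of the $\Sigma_i$ are called {\sf elementary}. An {\sf arrow of length $N\ge1$} is a triple $(x,y,\ell)$ obtained by composing $N$ elementary arrows,
and we write it as $x\to y$. The image of the iterated fiber product of $\Sigma_i,\dots,\Sigma_{i+N-1}$ is a projective closed subset
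\begin{equation*}
\Sigma_{i,N}\subset\Tot(\omega_{X_i}^{-1}\boxtimes\omega_{X_{i+N}}).
\end{equation*}
It is finite over $X_i\times X_{i+N}$, and the arrows of length $N$ starting in $X_i$ are exactly its points with $\ell\ne0$.
As before, an arrow $x\to y$ gives $\omega_x\le\omega_y$, and it is called generic if $x$ and $y$ are.
For a generic arrow $\td(y/x)=\td(x/y)$. Let $r$ be the largest value of this number, and call a generic arrow {\sf maximal} if it attains $r$.

By Proposition~\ref{spec}(1) and conjugation, every generic point is the source and the target of generic elementary arrows.
If $a\to b\to c$ are generic arrows, one of them is maximal, and $c$ is independent of $a$ over $b$, then the composition is maximal.
Hence every generic point is the source and the target of maximal arrows, and there is a maximal arrow whose length is divisible by $m$ and whose source lies in $X_0$.

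\begin{lemma}\label{field}
To every generic point $b$ of every $X_i$ one can attach, equivariantly under $\operatorname{Aut}(\C/k)$, an algebraically closed subfield $e(b)\subset\acl b$
of transcendence degree $n-r$ over $k$, so that $e(a)=e(b)$ for every generic arrow $a\to b$.
\end{lemma}
\begin{proof}
Let $a\to b\to c$ be maximal arrows. We claim that
\begin{equation}\label{meet}
\acl a\cap\acl b=\acl b\cap\acl c
\end{equation}
and that this field has transcendence degree $n-r$. Neither side changes if we conjugate $c$ over $\acl b$, so we may assume that $c$ is independent of $a$ over $b$.
Then $\td(c/a)=\td(c/b)=\td(c/a,b)=r$, so $c$ has the same locus over $\acl a$, over $\acl b$ and over $\acl{a,b}$. The smallest field of definition of this locus
is contained in $e=\acl a\cap\acl b$, so $c$ has transcendence degree at most $r$ over $e$.
On the other hand, $\td(b/a)=r$ gives $\td(e/k)\le n-r$. As $\td(k(c)/k)=n$, we conclude that $\td(e/k)=n-r$ and $e\subset\acl c$.
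The right hand side of \eqref{meet} also has transcendence degree at most $n-r$, which proves the claim.

By \eqref{meet} this field depends only on $b$, and we denote it by $e(b)$. By construction $e(a)=e(b)$ for every maximal arrow $a\to b$.
If $a\to b$ is any generic arrow, choose a maximal arrow $b\to c$ with $c$ independent of $a$ over $b$. Then $a\to c$ is maximal, so $e(a)=e(c)=e(b)$.
\end{proof}

\subsection{The fibrations}

The field $e(b)$ is stable under $\operatorname{Aut}(\C/k(b))$, so it is algebraic over $e(b)\cap k(b)$. The latter field is algebraically closed in $k(b)$.
It defines a dominant rational map
\begin{equation*}
f:X_i\dashrightarrow B_i,\qquad e(b)=\acl{f(b)},
\end{equation*}
to a smooth projective variety of dimension $n-r$. For a generic point $\beta\in B_i$ let $\Phi_\beta\subset X_i$ be the fiber over $\beta$ of the closure of the graph of $f$.
It is irreducible of dimension~$r$, and it is the locus over $\acl\beta$ of any generic point $b$ with $f(b)=\beta$. The notation $\Phi_\beta$ will always imply that $\beta$ is generic.

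\begin{lemma}\label{fibers}
\begin{enumerate}
\item The canonical bundle of $X_i$ is torsion on the normalization of $\Phi_\beta$.
\item If $a\to b$ is a maximal arrow of length $N$, then there is an arrow of length $N$ from every point of $\Phi_{f(a)}$ to every point of $\Phi_{f(b)}$.
\item If $x\in\Phi_\alpha$, $y\in\Phi_\beta$, and either $x=y$ or there is an arrow $x\to y$, then $\acl\alpha=\acl\beta$.
\item The map $f$ is defined at every point of $\Phi_\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(a,b,\ell)$ be a maximal arrow. By dimension, the locus of $b$ over $\acl a$ is $\Phi_{f(b)}$. So the locus of the arrow over $\acl a$
is a finite cover of $\Phi_{f(b)}$ on which the canonical bundle has a nonzero section. In the same way a maximal arrow with source $b$ gives a finite cover of $\Phi_{f(b)}$ on which
the anticanonical bundle has a nonzero section. This proves (1).

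The locus of $(a,b,\ell)$ over $e(a)=e(b)$ has dimension $2r$, so it surjects onto $\Phi_{f(a)}\times\Phi_{f(b)}$.
By (1) the tautological section has no zeros on it. This proves (2).

In the situation of (3), part (2) gives arrows $a\to x$ and $y\to c$ with $a$ and $c$ generic, $e(a)=\acl\alpha$ and $e(c)=\acl\beta$. Apply Lemma~\ref{field} to the composition $a\to c$.

Finally, suppose that $f$ is not defined at $x\in\Phi_\beta$. By Zariski's main theorem the fiber of the closure of the graph over $x$ has a component of positive dimension through $\beta$.
Let $\beta'$ be a point with this locus over $\acl{x,\beta}$. It specializes to $\beta$, so it is generic in $B_i$.
We have $x\in\Phi_{\beta'}$ and $\acl{\beta'}\ne\acl\beta$, contrary to (3).
\end{proof}

By (4) there are dense open subsets $X_i^\circ\subset X_i$ and $B_i^\circ\subset B_i$ such that $f:X_i^\circ\to B_i^\circ$ is smooth and proper.
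By (1), after shrinking them, we can choose an integer $\rho>0$ and nowhere vanishing sections $\eta_i$ of $\omega^{\otimes\rho}$ on $X_i^\circ$.
If $(x,y,\ell)\in\Sigma_i$ with $x\in X_i^\circ$ and $y\in X_{i+1}^\circ$, we define the {\sf ratio} of this point as the number $\lambda$ such that
$\ell^{\otimes\rho}(\eta_i(x))=\lambda\,\eta_{i+1}(y)$.

\begin{prop}\label{base}
There are a birational map $g_i:B_i\dashrightarrow B_{i+1}$ and a nonzero rational function $\lambda_i$ on $B_i$ with the following property.
If $(x,y,\ell)\in\Sigma_i$ and $x\in\Phi_\alpha$, then $y\in\Phi_{g_i(\alpha)}$ and the ratio is $\lambda_i(\alpha)$.
\end{prop}
\begin{proof}
Write $\Sigma=\Sigma_i$. Let $(x_0,y_0,\ell_0)$ be an elementary arrow with $x_0\in\Phi_\alpha$ and $y_0\in\Phi_\beta$.
We claim that the connected component of $\Sigma_{x_0}$ through this point maps to $\Phi_\beta$, and that the ratio is constant on it.
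Let $C$ be an irreducible component through the point, and let $(x_0,y,\ell)$ have locus $C$ over $\acl{x_0}$.
Then $\ell\ne0$, $y\in X_{i+1}^\circ$, and $f(y)$ is generic since it specializes to $\beta$. By Lemma~\ref{fibers}(3) the point $f(y)$ is defined over $\acl\alpha\subset\acl{x_0}$.
So $C$ maps to $\Phi_{f(y)}$, and $f(y)=\beta$. The ratio is a regular function on the projective variety $C$, hence a nonzero constant.
Repeating this for the adjacent components, we get the claim. In the same way the connected component of $\Sigma^{y_0}$ through the point maps to $\Phi_\alpha$ and consists of arrows.
By Proposition~\ref{spec}(2),(3) these components are the whole fibers $\Sigma_{x_0}$ and $\Sigma^{y_0}$.

Now let $(x,y,\ell)$ be a generic elementary arrow, and put $\alpha=f(x)$, $\beta=f(y)$. Its locus over $\acl\alpha=\acl\beta$ lies over $\Phi_\alpha\times\Phi_\beta$ and surjects
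onto both factors. The ratio is a nonzero constant $\lambda$ on this locus. By the claim, a point of $\Sigma$ lies over $\Phi_\alpha$ if and only if it lies over $\Phi_\beta$, and then its ratio is $\lambda$.
Hence $\beta$ and $\lambda$ are fixed by $\operatorname{Aut}(\C/k(\alpha))$, and $\alpha$ is fixed by $\operatorname{Aut}(\C/k(\beta))$.
So $k(\alpha)=k(\beta)$ and $\lambda\in k(\alpha)$, which defines $g_i$ and $\lambda_i$.
\end{proof}

\section{Log discrepancies on the base}\label{s-vol}

Fix a generic point $\beta_0\in B_0$ and put $\beta_{j+1}=g_j(\beta_j)$ for $j\ge0$. All these points generate the same subfield $K\subset\C$.
The fiber $\Phi_j=\Phi_{\beta_j}$ is a smooth projective variety over $K$ with function field $k(X_j)$. Note that the resulting embedding $K\subset k(X_j)$ depends on $j$
and not only on its residue modulo $m$. By Proposition~\ref{base} there are rational $\rho$-canonical forms $\theta_j\in K^\times\eta_j$, with $\theta_0=\eta_0$, such that
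every arrow of length $N$ starting on $\Phi_j$ ends on $\Phi_{j+N}$ and takes $\theta_j$ to $\theta_{j+N}$.

\subsection{Weights of forms}

All valuations are trivial on $k$. A {\sf divisorial valuation} of a function field is $w=\gamma\cdot\ord_Q$, where $Q$ is a prime divisor on a smooth model and $\gamma\in\Q_{>0}$.
As in \cite{MN}, the {\sf weight} of a rational $\rho$-canonical form $\theta$ is
\begin{equation*}
\wt_w(\theta)=\gamma\,(1+\ord_Q(\theta)/\rho).
\end{equation*}
By the ramification formula it does not change if we pass to a finite extension of the field and extend $w$. An $n$-form is regular along $Q$ if and only if its weight is positive.
For a divisorial valuation $v$ of $K$ with value group $\mathbb Z$ put
\begin{equation*}
h_j(v)=\min\{\wt_w(\theta_j)\mid w\text{ is a divisorial valuation of }k(X_j)\text{ extending }v\}.
\end{equation*}
This is the log canonical threshold of the fiber over the divisor of $v$ with respect to the boundary $-\operatorname{div}(\theta_j)/\rho$.
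In particular, the minimum is attained on a log resolution.

\begin{prop}\label{weights}
We have $h_{j+1}(v)\le h_j(v)$.
\end{prop}
\begin{proof}
For a $K$-inequality the function fields and the forms are identified, and there is nothing to prove.
So let the step be given by a functor $F$, and write $X=X_j$, $Y=X_{j+1}$. Assume that $h_{j+1}(v)>p/d$ for integers $p$ and $d>0$. We will show that $h_j(v)>p/d$.

Choose $t\in K$ with $v(t)=1$ and put $K'=K(z)$, where $z^d=t$. Let $B'\to B_{j+1}$ be a smooth projective model of $K'$ on which the unique extension of $v$ corresponds to a divisor $P$.
After shrinking $B_{j+1}^\circ$, the triples
\begin{equation*}
(y,z,\xi),\qquad y\in X_{j+1}^\circ,\quad z^d=t(f(y)),\quad \xi\in\omega_{Y,y},\quad \xi^{\otimes\rho}=z^{-p\rho}\theta_{j+1}(y)
\end{equation*}
form a finite \'etale cover of $X_{j+1}^\circ$, possibly disconnected. Let $Y'$ be a smooth projective compactification of it with morphisms $\sigma:Y'\to Y$ and $Y'\to B'$.
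Then $\xi$ is a rational $n$-form on $Y'$ with no poles over the generic point of $B'$. Its weight along a divisor which dominates $P$ is at least $h_{j+1}(v)-p/d>0$.
So $\xi$ is regular over an open subset $U\subset B'$ which meets $P$.

Let $R$ be a finite extension of $k(X)$ which contains $K'$ and over which there is an $n$-form $\alpha$ with $\alpha^{\otimes\rho}=z^{-p\rho}\theta_j$.
Let $w$ be an extension to $R$ of a valuation which computes $h_j(v)$. Choose a smooth affine model $S$ of $R$ on which $w$ corresponds to a divisor $Q$.
Shrinking $S$ around the generic point of $Q$, we may assume that $S$ maps to $U$ and that $T_S$ has a basis $\partial_1,\dots,\partial_n$.
For the tautological point $x\in X(R)$, formula \eqref{norm} gives
\begin{equation*}
\alpha(\partial_1\wedge\dots\wedge\partial_n)=\Psi(E_x,s_x(\alpha)).
\end{equation*}
Let $\Phi'$ be the fiber of $Y'_R\to B'_R$ over the tautological $R$-point. It is embedded in $\Tot(\omega_Y)_R$ by $(y,z,\xi)\mapsto(y,\xi)$.
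By the choice of the forms $\theta_j$, it contains the spectral variety of $(E_x,s_x(\alpha))$. So by Lemma~\ref{trace}(2) the right hand side is a sum of terms
$\pm\Psi(\sigma_*G,\xi)$, with $G$ coherent on $\Phi'$. The traces can be computed in cohomology with supports, and $\sigma$ is finite \'etale
over a neighborhood of the support of $\sigma_*G$. Hence $\Psi(\sigma_*G,\xi)=\Psi(G,\xi)$, where the second trace is taken on $Y'$.

Extend $G$ to a coherent sheaf $\mathcal G$ on the closed subscheme $S\times_{B'}Y'\subset S\times Y'$. The form $\xi$ is regular near this subscheme, so it is a Higgs field on $\mathcal G$.
Therefore $\Psi(G,\xi)=\Psi(\mathcal G,\xi)$ is a regular function on $S$. Thus $\alpha$ is regular along $Q$, and $0<\wt_w(\alpha)=h_j(v)-p/d$.
\end{proof}

\subsection{The volume}

Call a function $a$ on the divisorial valuations of $K$ with value group $\mathbb Z$ a {\sf discrepancy function} if it is positive and is the log discrepancy of a pair $(W,\Delta)$.
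Here $W$ is a smooth projective model of $K$ and $\Delta$ is a $\Q$-divisor, not necessarily effective.

\begin{lemma}\label{volume}
Let $a'\le a$ be discrepancy functions. If the stringy $E$-functions of the corresponding pairs agree after both variables are set equal, then $a'=a$.
\end{lemma}
\begin{proof}
The stringy $E$-function does not depend on the log resolution \cite[\S3]{Ba}. Choose a model on which both boundaries are supported on a simple normal crossing
divisor $\sum_{i\in I}D_i$, and let $D_J^\circ$ be its open strata. With both variables equal to $t$, the function for $a$ is
\begin{equation*}
\sum_{J\subset I}E(D_J^\circ;t,t)\prod_{i\in J}\frac{t^2-1}{t^{2a(D_i)}-1}.
\end{equation*}
For large real $t$ the Hodge--Deligne polynomial of each nonempty stratum is positive. So the sum is strictly decreasing in each $a(D_i)$, and the two boundaries coincide.
\end{proof}

Let $N$ be the length of a maximal arrow starting in $X_0$, chosen to be divisible by $m$.
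By Lemma~\ref{fibers}(2) there is an arrow of length $N$ from every point of $\Phi_{jN}$ to every point of $\Phi_{(j+1)N}$.

Let $y\in\Phi_j$ have coordinates in a field with a valuation $w$. Since $X_j$ is projective, $y$ extends to a point over the valuation ring, and $\omega_{X_j}^{\otimes\rho}$ gives a lattice in the line
containing $\theta_j(y)$. So the value $w(\theta_j(y))$ is defined. The sets $\Sigma_{j,N'}$ are projective too, so for every arrow $(y,y',\ell)$ of length $N'$ starting on $\Phi_j$
the map $\ell$ is integral. Thus
\begin{equation}\label{integral}
w(\theta_j(y))\le w(\theta_{j+N'}(y')),
\end{equation}
with equality if and only if $\ell$ is a unit at $w$.

Choose a closed point of the generic fiber of $f:X_0\dashrightarrow B_0$. For each $j\ge0$ it gives a finite Galois orbit $T_j\subset\Phi_{jN}(\bar K)$. Put
\begin{equation*}
c_j(v)=\frac1{\rho\,|T_j|}\sum_{y\in T_j}w(\theta_{jN}(y)),\qquad a_j(v)=h_{jN}(v)-c_j(v),
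\end{equation*}
where $w$ is any extension of $v$ to $\bar K$.

\begin{prop}\label{equal}
We have $c_j=c_{j+1}$ for all $j\ge0$.
\end{prop}
\begin{proof}
Neither $a_j$ nor $c_{j+1}-c_j$ changes if all the forms are multiplied by the same element of $K^\times$. So these functions are obtained from $a_0$ and $c_1-c_0$
by the automorphism of $K$ which takes $\beta_0$ to $\beta_{jN}$. In particular it is enough to treat $j=0$. We may assume that $K\ne k$.

Let us show that $a_0$ is a discrepancy function. Resolve $f$ to a morphism $\hat X\to B_0$ and put $\hat\Delta=-\operatorname{div}(\theta_0)/\rho$.
Then $K_{\hat X}+\hat\Delta\sim_\Q0$, and over the generic point of $B_0$ the variety $\hat X$ is smooth and $\hat\Delta=0$.
For such a fibration Ambro proved \cite[Thm.~0.2]{Am} that the discriminants on all sufficiently high models of the base are crepant pullbacks of one of them.
The coefficient of the discriminant at $v$ is $1-h_0(v)$, so $h_0$ is the log discrepancy of a pair.
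Next, let $y\in T_0$. By flattening there is a smooth projective model $W$ of $K$ whose normalization in $K(y)$ has a morphism to $X_0$ extending $y$.
The section $\theta_0(y)$ defines a Cartier divisor on this normalization, and $\rho\,|T_0|\,c_0(v)$ is the value of $v$ on the norm of that divisor to $W$.
Hence $a_0=h_0-c_0$ is the log discrepancy of a pair as well.

To see that $a_0$ is positive, let $y'$ be a point with locus $\Phi_N$ over $K$, and let $w$ be a valuation of $k(y')$ which computes $h_N(v)$. Extend $w$ to $\acl{y'}$.
The difference $\wt_w(\theta_N)-w(\theta_N(y'))/\rho$ is the log discrepancy of $w$ over the smooth variety $X_0$, so it is positive.
Every point of $T_0$ has an arrow to $y'$. So \eqref{integral} and Proposition~\ref{weights} give
\begin{equation*}
h_0(v)\ge h_N(v)>w(\theta_N(y'))/\rho\ge c_0(v).
\end{equation*}

Thus $a_0$ and $a_1$ are discrepancy functions of isomorphic pairs. We have $h_N\le h_0$ by Proposition~\ref{weights} and $c_0\le c_1$ by \eqref{integral}, so $a_1\le a_0$.
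By Lemma~\ref{volume} we get $a_1=a_0$, and therefore $c_1=c_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Fix $0\le i<m$. Choose a chain of $N$ generic elementary arrows from a point of $\Phi_N$ to a point of $\Phi_{2N}$, and let $x\to y$ be an arrow of this chain which belongs to $\Sigma_i$.
Choose $y_0\in T_0$ and $y_3\in T_3$. Adding an arrow of length $N$ at each end of the chain, we get an arrow $(y_0,y_3,\ell)$ of length $3N$ and inequalities
\begin{equation}\label{squeeze}
\omega_{y_0}\le\omega_x\le\omega_y\le\omega_{y_3}.
\end{equation}
The inequality \eqref{integral} holds for every pair of points in $T_0\times T_3$. By Proposition~\ref{equal} the averages of its two sides are equal, so it is an equality for every such pair.
Thus $\ell$ is a unit at every extension of every divisorial valuation of $K$.
The function field of the locus of $(y_0,y_3,\ell)$ is finite over $K$. So the tautological section has no zeros in codimension one on the normalization of this locus,
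and $\omega_{y_0}\sim\omega_{y_3}$. By \eqref{squeeze} we get $\omega_x\sim\omega_y$.
So $\Sigma_i$ contains a neutral generic arrow, and Theorem~\ref{crit} finishes the proof. \qed

\subsection{Descending chains}

When the canonical or the anticanonical class is big, equality of Betti numbers can take the place of the cycle.

\begin{prop}\label{big}
Let $F:\bD(X)\to\bD(Y)$ be fully faithful, with $\dim X=\dim Y$. If $K_X$ or $-K_Y$ is big, then $X\le_KY$.
If in addition $X$ and $Y$ have the same Betti numbers, then $F$ is an equivalence.
\end{prop}
\begin{proof}
Let $(x,y,\ell)$ be a generic arrow of the spectral correspondence $\Sigma$. The bundle $\omega_X^{-1}$ has a nonzero section on its locus over $\acl y$, and
$\omega_Y$ has a nonzero section on its locus over $\acl x$. A big line bundle remains big on every subvariety through a generic point.
So one of these loci is a point, and $\td(y/x)=\td(x/y)=0$.

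An irreducible component of $\Sigma_x$ through $(x,y,\ell)$ is the locus over $\acl x$ of another generic arrow, hence is a point. The same holds for $\Sigma^y$.
By Proposition~\ref{spec}(2),(3) both fibers consist of the single point $(x,y,\ell)$. So $k(x)=k(y)=k(x,y,\ell)$. The locus of the arrow is thus birational to $X$ and to $Y$, and
the tautological section on it shows that $X\le_KY$.

The log discrepancies of $(Y,0)$ are now at most those of $(X,0)$. With both variables equal to $t$, the stringy $E$-functions of these pairs are the Poincar\'e polynomials evaluated at $-t$.
If they agree, then $X$ and $Y$ are $K$-equivalent by Lemma~\ref{volume}, and Corollary~\ref{maincor}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dcc}]
By \cite{Ol} the numbers $\dim X_i$ do not increase, so after discarding finitely many terms we may assume that they are equal.
If $-K_{X_0}$ is big, then $X_i\le_KX_0$ by Proposition~\ref{big}, so all $-K_{X_i}$ are big. Thus in both cases Proposition~\ref{big} applies to every composition $\bD(X_j)\to\bD(X_i)$.
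A fully faithful functor induces a split injection on rational cohomology, so the sums of the Betti numbers of the $X_i$ are bounded.
Hence there is an infinite set of indices on which all Betti numbers are constant. The composition between any two of these indices is an equivalence,
and so is each of its fully faithful factors.
\end{proof}

\end{document}
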